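\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\setlist{nosep,topsep=1ex}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caS}{\mathcal{S}}

\title{Online Balanced Partitioning into Many Clusters\\ with Nearly Optimal Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Online Balanced Partitioning problem}, $n=k\ell$ vertices must be kept in $\ell$ clusters of exactly $k$ vertices each. Pairs of vertices are requested online. A request costs one unit if it crosses two clusters, and moving a vertex also costs one unit. The optimal deterministic competitive ratio was known to lie between $\Omega(k\ell)$ and $\min\{O(k^2\ell^2),\,2^{O(k)}\ell\}$.

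We show that this ratio is $k^2\ell$, up to factors polylogarithmic in $n$, whenever $k\ge3$ and $\ell$ exceeds a fixed polynomial in $k$. Thus a nearly linear dependence on $\ell$ does not require an exponential dependence on $k$, and the $\Omega(k\ell)$ lower bound is not tight.

The algorithm adapts an idea from Jin's memory allocator (2026): subsets outnumber their possible sums, so some bundles of objects have equal size and can replace one another. The lower bound uses sizes for which the only possible replacements are expensive.
\end{abstract}

\section{Introduction}

Processes that communicate often should run on the same server, but servers have limited capacity and migration is costly. Avin, Loukas, Pacut, and Schmid \cite{ALPS16,ABLPS20} introduced the following model of this trade-off.

Let $V$ be a set of $n=k\ell$ vertices, where $k,\ell\ge2$. A \defn{placement} is a map $P\colon V\to\{1,\dots,\ell\}$ in which every \defn{cluster} $P^{-1}(i)$ has exactly $k$ vertices. Starting from a given placement, an algorithm receives a sequence of \defn{requests}, each a pair $\{u,v\}$ of vertices. It pays in two ways:
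\begin{itemize}
\item A request costs $1$ if the current placement $P$ \defn{cuts} it, that is, if $P(u)\ne P(v)$.
\item Between requests, changing from $P$ to $P'$ costs $\dist(P,P'):=|\{v:P(v)\neq P'(v)\}|$.
\end{itemize}
An online algorithm is \defn{$\rho$-competitive} if it always pays at most $\rho\cdot\OPT+\beta$, where $\OPT$ is the optimal offline cost and $\beta$ depends only on $k$ and $\ell$. Capacities are exact: the online algorithm has no more room than the offline one. As is usual for this problem, running time is unrestricted. We study the following question.

\begin{quote}\centering\itshape
How does the optimal deterministic competitive ratio depend on $k$ and $\ell$?
\end{quote}

\paragraph*{Previous results.}
Avin et al.\ \cite{ALPS16,ABLPS20} gave an $O(k^2\ell^2)$-competitive algorithm. Pacut, Parham, and Schmid \cite{PPS21} proved that every deterministic algorithm has ratio $\Omega(k\ell)$ when $k\ge3$. They matched this bound for $k=3$, and also in the \emph{learning} variant, where some fixed placement cuts no request.

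Bienkowski, B\"ohm, Kouteck\'y, Rothvo\ss, Sgall, and Vesel\'y \cite{BBKRSV21} focused on the case where $\ell$ is much larger than $k$, as it is in data centers. Using Graver bases, they obtained the ratio $2^{O(k)}\ell$. This is optimal for constant $k$, but it gives no improvement over $O(k^2\ell^2)$ when $\ell$ is polynomial in $k$. In that range the known bounds were $\Omega(n)$ and $O(n^2)$.

\subsection{Our results}

\paragraph*{Upper bound.}
We give an algorithm whose ratio is nearly linear in $\ell$ and polynomial in $k$.

\begin{theorem}[Section~\ref{sec:alg}]\label{thm:upper}
Online Balanced Partitioning has a deterministic algorithm with competitive ratio
$O(k^2\ell\log^2n+k^{13}\sqrt{\ell}\log^4n)$.
For $\ell\ge k^{23}$, this is $O(k^2\ell\log^2n)$.
\end{theorem}

We have not optimized the exponent $23$. A simpler algorithm has ratio $O(k^5\ell\log n)$ for all $k$ and $\ell$ (Proposition~\ref{prop:warm}).

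\paragraph*{Lower bound.}
The second factor of $k$ is necessary.

\begin{theorem}[Section~\ref{sec:lb}]\label{thm:lower}
For $k\ge3$, every deterministic algorithm for Online Balanced Partitioning has competitive ratio $\Omega(k\ell\cdot\min\{k,\ell\}/\log^7n)$.
\end{theorem}

For $k\ge3$ and $\ell\ge k^{23}$, the two theorems determine the ratio up to a factor $O(\log^9n)$. For smaller $\ell$, a polynomial gap in $k$ remains. Theorem~\ref{thm:lower} also shows that the general problem is polynomially harder than its learning variant.

\paragraph*{Does randomization help?}
One ingredient of our algorithm, used alone, beats the deterministic lower bound.

\begin{proposition}[Section~\ref{sec:alg}]\label{prop:rand}
For all $k$ and $\ell$, there is a randomized $O(k\ell\log n)$-competitive algorithm against an oblivious adversary.
\end{proposition}

\subsection{Technical overview}

\paragraph*{Upper bound.}
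We borrow two ideas from memory reallocation. Farach-Colton, Kuszmaul, Sheffield, and Westover \cite{FKSW24} repair a tight packing by substituting one object for another of similar size. Jin \cite{Jin26} makes the substitutions exact by applying them to \emph{bundles} of objects. He obtains bundles of equal size from an argument of Erd\H{o}s and S\'ark\"ozy \cite{ES92}, which starts from the fact that there are far more subsets than subset sums.

Our objects are the connected components of the recent requests, which we keep uncut as in \cite{ALPS16}. When components of sizes $a$ and $b$ merge, we look for a cluster that holds a bundle of size $a$ next to a bundle of size $b$. Swapping the two components with these bundles costs $O(k)$. There are fewer than $k^2$ \emph{types} $\{a,b\}$, so it suffices to guess how many merges of each type will occur. This gives the following warm-up result, whose proof uses three short lemmas from Section~\ref{sec:plans}.

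\begin{proposition}\label{prop:warm}
For all $k$ and $\ell$, there is a deterministic $O(k^5\ell\log n)$-competitive algorithm.
\end{proposition}
\begin{proof}
Start with singleton components, and restart whenever no placement keeps all components uncut. The offline optimum pays at least $1$ between restarts.

A \emph{plan} is a forest of binary trees, one per cluster, whose leaves are the components. Its count vector records the number of internal nodes of each type. At a restart, fix one plan for each possible count vector $y$. Let $c$ count the merges of each type since the restart. By Lemma~\ref{lem:subst}, the plan for $y$ can be updated at cost $O(k)$ per merge as long as $y\ge c$.

Until the next restart, some $y$ satisfies $y\ge c$, because the forest of actual merges extends to a plan. By Lemma~\ref{lem:guess}, we can follow such a plan while switching plans $O(k^4\log n)$ times. A switch costs at most $n$ and there are fewer than $n$ merges. So we pay $O(nk^4\log n)$ between restarts.
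\end{proof}

To prove Theorem~\ref{thm:upper}, we must reduce the number of switches of cost $n$ to about $k$ per unit of $\OPT$. We keep multiplicative weights on placements, and seek a placement that is cheap to repair until about a $1/k$ fraction of the weight has been cut.

Suppose there is none. By sampling, we find $m\approx k\log n$ placements, each defeated by a set of requests that all the others satisfy. There are $2^m$ ways to combine these sets, but only $(n+1)^k$ multisets of component sizes. So two combinations produce bundles of exactly the same sizes. Substituting one family of bundles for the other repairs one of the placements, a contradiction (Lemma~\ref{lem:robust}). This is the equal-sum argument, with multisets of sizes in the role of sums. Jin needs many equal sums and therefore uses the sunflower lemma. We need only two, so the pigeonhole principle suffices.

Two difficulties remain. First, the repair is cheap only if few clusters are affected. We show that the opposite case is rare (Lemma~\ref{lem:rounds}). Second, the repairs must be found online. For this we give a version of the warm-up algorithm that stays close to a given placement, which makes its switches cheap (Lemma~\ref{lem:local}).

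\paragraph*{Lower bound.}
As in \cite{FKSW24,Jin26}, we choose sizes with no unintended additive coincidences. We construct components that can be packed in $R\approx\min\{k,\ell\}$ essentially different ways, any two at distance nearly $n$. For each packing there is an \emph{attack} that rules it out and costs nothing in the other packings. An offline algorithm survives an attack on its own packing with ten moves, because it knows which vertices will not be requested. The online algorithm pays nearly $n$, whether it stays or leaves. Averaging over $R$ offline algorithms gives a ratio of nearly $nR$.

\subsection{Related works}

\paragraph*{Online partitioning.}
With clusters of capacity $(2+\epsilon)k$ for the online algorithm and fixed $\epsilon>0$, the ratio $O(k\log k)$ is achievable \cite{ABLPS20}. Smaller augmentation was studied by Rajaraman and Wasim \cite{RW22} and, in the learning variant, by Henzinger, Neumann, R\"acke, and Schmid \cite{HNRS21}. Better bounds are known for requests along a ring, also with augmentation \cite{RSZ23,BBET26}. For exact capacities and $\ell=2$, Bienkowski and Schmid \cite{BS24} gave a randomized $\widetilde O(n^{7/4})$-competitive algorithm, which Proposition~\ref{prop:rand} improves. Their algorithm also exploits arithmetic relations among component sizes.

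\paragraph*{Techniques.}
Our weights follow the weighted majority algorithm \cite{LW94} and its variant for a moving expert \cite{HW98}. Blum and Burch \cite{BB00} applied these to metrical task systems. Eisenbrand and Shmonin \cite{ES06} used equal subset sums of vectors to sparsify integer solutions. Our encoding of constraints by sizes follows the pattern of the classical reductions to numerical partition problems \cite{GJ79}. The use of a few unrequested vertices by the offline algorithm goes back to \cite{PPS21}. For makespan scheduling, it was recently shown that one arrival can force exponentially large migration \cite{Mig26}.

\subsection*{Paper organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:comb} proves the lemmas on bundles. The upper bounds are in Section~\ref{sec:alg} and the lower bound is in Section~\ref{sec:lb}. Section~\ref{sec:con} lists open questions.

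\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notations.}
We write $[m]=\{1,\dots,m\}$ and $\log=\log_2$. Vectors are compared coordinatewise.

\paragraph*{Components.}
We view requests as edges on $V$. The \emph{components} of an edge set $E$ are the connected components of $(V,E)$. A placement \emph{respects} a partition of $V$ if each part lies within one cluster. It respects $E$ if it cuts no edge of $E$.

A cluster is \emph{exposed} by $E$ if some edge of $E$ has exactly one endpoint in it. Let $\ex(P,E)$ be the number of clusters of $P$ exposed by $E$.

\section{Combinatorial lemmas}\label{sec:comb}

\subsection{Plans and substitution}\label{sec:plans}

A \emph{type} is a multiset $\{a,b\}$ of positive integers with $a+b\le k$. There are $\tau=\lfloor k^2/4\rfloor$ types.

Let $\caP$ be a family of disjoint nonempty vertex sets of size at most $k$, called \emph{pieces}. A \emph{plan} for $\caP$ is a forest of full binary trees whose leaves are the pieces and in which every tree has total size $k$. Each node represents the \emph{bundle} of vertices below it, and each tree is stored in its own cluster. The type of an internal node is the pair of sizes of its children. The \emph{count vector} $y\in\Z_{\ge0}^\tau$ lists the number of internal nodes of each type.

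\begin{lemma}\label{lem:subst}
Suppose a plan has a node of type $t=\{a,b\}$, and let $A,B$ be distinct leaves of sizes $a,b$. By moving at most $2k$ vertices, we obtain a plan in which $A$ and $B$ are replaced by the leaf $A\cup B$. The count of $t$ drops by one, and the other counts do not change.
\end{lemma}
\begin{proof}
Two distinct nodes of equal size have disjoint subtrees, and swapping these subtrees preserves the count vector. Let $\nu$ be a node of type $t$. Swap $A$ with a child of $\nu$ of size $a$, and then swap $B$ with the other child of $\nu$. Either swap may be trivial. At most $2a+2b$ vertices move. Finally, turn $\nu$ into a leaf.
\end{proof}

Let $e_1,\dots,e_{k-1}$ be the unit vectors of $\Z^{k-1}$, and put $e_k:=0$. Define
\[
h(\caP):=\sum_{A\in\caP}e_{|A|},\qquad g_{\{a,b\}}:=e_{a+b}-e_a-e_b .
\]

\begin{lemma}\label{lem:realize}
A vector $y\in\Z_{\ge0}^\tau$ is the count vector of a plan for $\caP$ if and only if $h(\caP)+\sum_ty_tg_t=0$.
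\end{lemma}
\begin{proof}
Joining two pieces of sizes $a,b$ adds $g_{\{a,b\}}$ to $h$, and $h=0$ exactly when all pieces have size $k$. This proves necessity.

For sufficiency, perform $y_t$ joins of each type $t=\{a,b\}$, in order of increasing $a+b$. For $s<k$, all joins that create a piece of size $s$ precede all joins that consume one. So coordinate $s$ first rises and then falls, ending at $0$. It is never negative, so every join can be performed.
\end{proof}

\begin{lemma}\label{lem:guess}
Let $Y\subseteq\{0,\dots,n\}^\tau$, and let $c\in\Z_{\ge 0}^\tau$ increase online. Suppose that at all times some $y\in Y$ satisfies $y\ge c$. Then we can deterministically maintain such a $y$ while changing it $O(k^4\log n)$ times.
\end{lemma}
\begin{proof}
When a choice is needed, let $Y'=\{y\in Y:y\ge c\}$. Call $y\in Y'$ \emph{low in $t$} if fewer than $|Y'|/\tau$ vectors $y'\in Y'$ have $y'_t\le y_t$. Applying this definition to the low vector with the largest $y_t$ shows that fewer than $|Y'|/\tau$ vectors are low in $t$. Hence some $y\in Y'$ is low in no coordinate, and we choose it.

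We keep $y$ until $c_t>y_t$ for some $t$. By then $Y'$ has lost at least a $1/\tau$ fraction of its vectors. This can happen at most $\tau\ln|Y|\le\tau^2\ln(n+1)$ times.
\end{proof}

\subsection{Robust placements}

Fix an integer $x\ge1$, and set
\[
m:=\lceil k\log(n+1)\rceil+1,\qquad \delta:=\frac1{8m},\qquad D:=mkx .
\]
Let $\pi$ be a probability distribution on placements. An edge set $E$ is \emph{light} if $P\sim\pi$ respects $E$ with probability at least $1-\delta$. A placement $Q$ is \emph{robust} if every light $E$ with $\ex(Q,E)\le x$ is respected by some placement within distance $D$ of $Q$.

\begin{lemma}\label{lem:robust}
For every $\pi$, a placement $Q\sim\pi$ is robust with probability greater than $1/2$.
\end{lemma}
\begin{proof}
Suppose not. For each non-robust $Q$, fix a light set $E(Q)$ witnessing this. Draw $Q_1,\dots,Q_{2m}$ independently from $\pi$ conditioned on being non-robust, and let $E_i=E(Q_i)$. For $i\ne j$, the placement $Q_i$ fails to respect $E_j$ with probability at most $2\delta$. So it respects all $E_j$ with $j\neq i$ with probability at least $1-4m\delta=1/2$. In some outcome at least $m$ indices $i$ have this property. Keep $m$ of them and renumber them $1,\dots,m$.

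Let $F_i\subseteq E_i$ be the edges cut by $Q_i$, and let $G=\bigcup_{i\in[m]}(E_i\setminus F_i)$. Each $Q_i$ respects $G$ and every $F_j$ with $j\ne i$. For $I\subsetneq[m]$, put
\[
G_I:=G\cup\bigcup_{j\in I}F_j .
\]
Every $Q_i$ with $i\notin I$ respects $G_I$, so the components of $G_I$ have size at most $k$. Their sizes form one of at most $(n+1)^k<2^m-1$ multisets. Hence there are distinct $I,J\subsetneq[m]$ such that $G_I$ and $G_J$ have the same multiset of component sizes. By symmetry, assume there is an $i\in I\setminus J$.

Let $U$ be the union of the components of $G$ that contain an endpoint of an edge in $F_1\cup\dots\cup F_m$. A component containing an endpoint from $F_j$ lies in a cluster of $Q_j$ exposed by $E_j$. Therefore $|U|\le mkx=D$. Outside $U$, both $G_I$ and $G_J$ have the same components as $G$. So there is a size-preserving bijection from the components of $G_I$ in $U$ to those of $G_J$ in $U$.

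The placement $Q_i$ respects $G_J$. Move each component of $G_I$ in $U$ to the cluster in which $Q_i$ stores its partner. All clusters keep their size, and only vertices of $U$ move. The new placement respects $G_I\supseteq E_i$, contradicting the choice of $E_i$.
\end{proof}

\section{The algorithm}\label{sec:alg}

The next lemma finds online the repairs whose existence is guaranteed by Lemma~\ref{lem:robust}. We prove it in Section~\ref{sec:local}.

\begin{lemma}\label{lem:local}
Let $Q$ respect a partition of $V$ into components, and let $D\ge1$ be an integer. Components are merged online, two at a time. Suppose that after each merge some placement within distance $D$ of $Q$ respects the components. Then a deterministic procedure that starts at $Q$ can maintain a placement respecting the components, at total moving cost $O(kT+k^{10}D\log n)$ for $T$ merges.
\end{lemma}

\subsection{Basic definitions}

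Set $\theta:=1/(16n^2)$, $B:=\lceil\sqrt\ell\rceil$, and $x:=24B$. Define $m,\delta,D$ as above.

\paragraph*{Weights and phases.}
We divide the requests into \emph{phases}. During a phase, each placement $P$ has a fixed weight $w(P)$, and $Z$ denotes the total weight. At the start, the initial placement has weight $1$ and all others have weight $0$.

A placement is \emph{live} if it respects the requests of the current phase so far. The phase ends with the first request that brings the total live weight below $Z/2$. Let $\gamma(P',P)$ be the least offline cost of serving this phase, starting at $P'$ and ending at $P$. The weights for the next phase are
\[
w_{\mathrm{new}}(P):=\sum_{P'}w(P')\,\theta^{\gamma(P',P)} .
\]

\paragraph*{Eras.}
Consecutive phases are grouped into \emph{eras}. An era ends with the first phase after which $Z$ is at most $2^{-B}$ times its value at the start of the era. Let $H$ be the set of requests of the current era so far. A placement $P$ is \emph{tidy} if $\ex(P,H)\le x/2$.

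\subsection{Implementation}

A phase consists of \emph{rounds}. Let $E$ be the set of requests of the current phase so far. Each round proceeds as follows.
\begin{enumerate}
\item Let $\pi$ be the distribution on live placements with probabilities proportional to $w$. Move to a live placement $Q$ that is tidy and robust for $\pi$. One exists by Lemma~\ref{lem:tidy}.
\item Run the procedure of Lemma~\ref{lem:local} from $Q$ on the components of $E$.
\item End the round after serving the first request upon which
\begin{enumerate}[label=(\alph*)]
\item the phase ends, or
\item the live weight is below $1-\delta$ times its value at the start of the round, or
\item $\ex(Q,E)>x$.
\end{enumerate}
This last request is not passed to the procedure.
\end{enumerate}
While (b) and (c) fail, $E$ is light for $\pi$ and $\ex(Q,E)\le x$. Since $Q$ is robust, the hypothesis of Lemma~\ref{lem:local} holds throughout the round.

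\subsection{Analysis}

\begin{lemma}\label{lem:phases}
There are $O(\OPT\log n)$ completed phases and $O(\OPT\log n/B)$ completed eras. Each era has at most $3B$ phases.
\end{lemma}
\begin{proof}
We have $\gamma(P',P)\ge\dist(P',P)$, and at most $n^{2j}$ placements are at distance $j$ from $P'$. Hence $\sum_{P\ne P'}\theta^{\gamma(P',P)}\le\sum_{j\ge1}16^{-j}=1/15$. If $P'$ is not live at the end of the phase, then $\gamma(P',P')\ge1$. So
\[
Z_{\mathrm{new}}\le Z/2+\theta Z+Z/15\le 3Z/4 .
\]
On the other hand, the optimal solution contributes at least $\theta^{\OPT}$ to $Z$ at all times. This gives the first two bounds. The third follows from $(3/4)^3<1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rand}]
The phases depend only on the requests. In each phase, draw independent placements with probabilities $w/Z$, and always occupy the first one that is live. Each is live just before the last request of the phase with probability at least $1/2$. So we use at most two placements in expectation and pay $O(n)$ per phase. Now apply Lemma~\ref{lem:phases}.
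\end{proof}

\begin{lemma}\label{lem:tidy}
At the start of every round, some live placement is both tidy and robust.
\end{lemma}
\begin{proof}
Let $P$ be live and not tidy. Then requests from earlier phases of the era expose more than $x/2$ clusters of $P$. Consider any offline solution for those phases that ends at $P$. Each unit of its cost involves two clusters. A cluster involved in no payment never changes and is not exposed. So the solution costs more than $x/4$.

Let $Z_0\le2^BZ$ be the total weight at the start of the era. Expand the current weights as sums over sequences of placements at the phase boundaries of the era. For a sequence of total cost $\gamma>x/4$, we have $\theta^\gamma\le2^{-x/4}(2\theta)^\gamma$. Also $\sum_P(2\theta)^{\dist(P',P)}\le2$ for every $P'$, and the era has at most $3B$ phases. Thus the live placements that are not tidy have total weight at most
\[
2^{-x/4}\cdot2^{3B}Z_0\le2^{4B-6B}Z\le Z/4 .
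\]
The live weight is at least $Z/2$, so $Q\sim\pi$ is tidy with probability at least $1/2$. By Lemma~\ref{lem:robust}, it is robust with probability greater than $1/2$.
\end{proof}

\begin{lemma}\label{lem:rounds}
Each phase has $O(k\log n)$ rounds ending by (a) or (b). Each era has at most $4n/x$ rounds ending by (c).
\end{lemma}
\begin{proof}
The live weight stays between $Z/2$ and $Z$ until the phase ends. So $O(1/\delta)$ rounds of the phase end by (b), and at most one ends by (a).

Consider a round ending by (c). At its start $H$ exposes at most $x/2$ clusters of $Q$, and at its end $H\supseteq E$ exposes more than $x$. Each newly exposed cluster was a union of components of $H$, and one of them has since merged with another component. So more than $x/2$ distinct components took part in merges, and the number of components of $H$ fell by at least $x/4$. This number is at most $n$ and never increases within an era.
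\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper} assuming Lemma~\ref{lem:local}]
We omit additive terms that depend only on $k$ and $\ell$. By Lemmas~\ref{lem:phases} and~\ref{lem:rounds}, the number of rounds is
\[
O\!\left(\Big(k\log n+\frac{n}{xB}\Big)\OPT\log n\right)=O(k\log^2n)\cdot\OPT ,
\]
since $xB\ge\ell$. A request that neither merges two components of $E$ nor ends a round is free. As $D=O(k^2\sqrt\ell\log n)$, a round with $T$ merges costs
\[
O\big(n+kT+k^{12}\sqrt\ell\log^2n\big).
\]
A phase has fewer than $n$ merges, so the terms $kT$ sum to $O(kn\log n)\cdot\OPT$. The other terms sum to $O(k^2\ell\log^2n+k^{13}\sqrt\ell\log^4n)\cdot\OPT$.

If $\ell\ge k^{23}$, then $\sqrt\ell/k^{11}\ge\ell^{1/46}=\Omega(\log^2n)$, so the first term dominates.
\end{proof}

\subsection{Staying close to a placement}\label{sec:local}

We now prove Lemma~\ref{lem:local}. The idea is to keep a plan for only a few clusters, and to borrow from the other clusters only bundles that can be replaced.

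\paragraph*{Homes and stages.}
Call the clusters of $Q$, viewed as vertex sets, \emph{homes}. A home is \emph{crossed} if it is not a union of current components. A placement within distance $D$ of $Q$ leaves all but at most $D$ homes unchanged in their own clusters. So the hypothesis implies that at most $D$ homes are ever crossed.

An uncrossed home \emph{offers} the type $\{a,b\}$ if it contains disjoint sets of sizes $a$ and $b$, each a union of components. Merges never create offers.

Every home is \emph{clean} or \emph{dirty}. All homes start clean, a home becomes dirty when it is crossed, and dirty homes stay dirty. A type is \emph{scarce} if the number of clean homes offering it lies between $1$ and $2kD$.

We work in \emph{stages}. At the start of a stage, as long as some type is scarce, we pick one and declare all clean homes offering it dirty. The stage ends after the first merge that makes some type scarce. Hence
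\begin{equation}\label{eq:abundant}
\text{before each merge, a type offered by one clean home is offered by more than $2kD$ of them.}
\end{equation}
Each type is picked at most once. So there are at most $\tau+1$ stages and at most $D+2kD\tau\le k^3D$ dirty homes.

\paragraph*{Local plans.}
A \emph{loan} of type $\{a,b\}$ is a clean home, divided into unions of components of sizes $a$, $b$, and $k-a-b$. The third part is omitted if it is empty. A \emph{local plan} consists of
\begin{itemize}
\item at most $kD$ loans, on distinct homes, and
\item a plan whose pieces are the parts of the loans and the components in the union of the dirty homes.
\end{itemize}
The trees are stored in the clusters of the dirty and loaned homes. Every other home stays where $Q$ puts it. The resulting placement respects the components and is within distance $k(k^3D+kD)\le2k^4D$ of $Q$.

A merge is \emph{clean} if both components lie in the same clean home, and \emph{dirty} otherwise. We update a local plan for a merge in three steps.
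\begin{enumerate}
\item If a loaned home contains one of the two components, transfer its loan. Choose a clean home that offers the same type, is not on loan, and contains neither component. By \eqref{eq:abundant}, there are at least $(2kD+1)-kD-2\ge1$ choices. Substitute its parts for the old parts, return the old home to its own cluster, and move the tree stored there to the cluster of the new home. This moves at most $3k$ vertices and happens at most twice.
\item Add each clean home that the merge will cross to the plan, as an arbitrary tree on its components. No vertex moves and no count decreases.
\item If the merge is dirty, both components are now leaves. Apply Lemma~\ref{lem:subst}.
\end{enumerate}
Let $c$ count the dirty merges of each type in the current stage. A local plan with count vector $y$ at the start of the stage can be updated in this way, at cost $O(k)$ per merge, as long as $y\ge c$. Let $Y$ be the set of count vectors of all local plans at the start of the stage.

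\begin{claim}\label{clm:survive}
At all times in the stage, some $y\in Y$ satisfies $y\ge c$.
\end{claim}
\begin{proof}
Let $P$ be a placement within distance $D$ of $Q$ that respects the current components. Let $W$ be the set of homes that were dirty when the stage started. Let $W'$ consist of $W$ and the at most $D$ homes that $P$ does not leave unchanged. Then $W'$ contains all currently dirty homes, and its union is a union of clusters of $P$.

Take as pieces the components in this union at the start of the stage. Join them according to the merges that have occurred since, and then join the results arbitrarily within each cluster of $P$. This gives a plan with count vector $y\ge c$. It remains to replace the homes of $W'\setminus W$ by loans.

Let $A\in W'\setminus W$. At the start of the stage $A$ was clean, say with components of sizes $s_1,\dots,s_r$. It offered the types $t_i=\{s_1+\dots+s_{i-1},\,s_i\}$ for $2\le i\le r$, and its components contribute $-\sum_{i=2}^rg_{t_i}$ to $h$. Discard these components, and take one loan of each type $t_2,\dots,t_r$ instead. Over all $A$, this uses at most $kD$ loans. By \eqref{eq:abundant}, they can be taken from distinct homes that were clean at the start of the stage.

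The parts of a loan of type $t=\{a,b\}$ contribute $-g_t-g_{t'}$ to $h$, where $t'=\{a+b,k-a-b\}$. The second term is absent if $a+b=k$. For each loan with $a+b<k$, increase $y_{t'}$ by one. Then $h+\sum_ty_tg_t$ is still zero. By Lemma~\ref{lem:realize}, the new $y\ge c$ belongs to $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
At the start of a stage, fix one local plan for each $y\in Y$, and simulate its updates while $y\ge c$. By Claim~\ref{clm:survive} and Lemma~\ref{lem:guess}, we can follow one of these plans while switching $O(k^4\log n)$ times in the stage. All placements involved are within distance $2k^4D$ of $Q$, so a switch costs $O(k^4D)$. The same bound holds for the move at the start of a stage. There are $O(k^2)$ stages, so these moves cost $O(k^{10}D\log n)$ in total. The updates cost $O(kT)$.
\end{proof}

\section{Lower bound}\label{sec:lb}

Let $\lambda:=\lceil\log n\rceil$, and let $C$ be a sufficiently large constant. If $\min\{k,\ell\}<C\lambda^7$, then Theorem~\ref{thm:lower} follows from the $\Omega(k\ell)$ bound of \cite{PPS21}. From now on assume $\min\{k,\ell\}\ge C\lambda^7$.

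\begin{lemma}\label{lem:hard}
There are integers $R=\Omega(\min\{k,\ell\}/\lambda^6)$ and $\Delta=\Omega(n/\lambda)$ with $\Delta\le n/8$, placements $P_0,\dots,P_{R-1}$, and partitions $\caS_0,\dots,\caS_{R-1}$ of $V$ with the following properties.
\begin{enumerate}
\item $P_z$ respects $\caS_r$ whenever $z\ne r$.
\item For every placement $Q$ there is an $r$ such that all placements respecting $\caS_r$ are at distance at least $\Delta$ from $Q$.
\item For every $r$ and every set $U$ of at most $n/4$ vertices, some placement within distance $5$ of $P_r$ cuts no pair of vertices of $U$ that lie in the same part of $\caS_r$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} assuming Lemma~\ref{lem:hard}]
The input consists of $N$ \emph{attacks}. At the start of an attack, apply the second property to the online placement to choose $r$. Repeatedly request two vertices from the same part of $\caS_r$ that the online algorithm currently separates. Stop after $\Delta$ requests, or earlier if no such pair exists. In either case the online algorithm pays at least $\Delta$ during the attack.

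Some value $z$ is chosen in at most $N/R$ attacks. An offline algorithm moves to $P_z$ and pays nothing in the other attacks. For an attack on $z$, apply the third property to the at most $2\Delta\le n/4$ vertices that it requests. The offline algorithm moves to the resulting placement and returns afterwards, at total cost at most $10$. So $\OPT\le n+10N/R$. Letting $N\to\infty$ shows that the ratio is at least $R\Delta/10=\Omega(n\min\{k,\ell\}/\lambda^7)$.
\end{proof}

To prove Lemma~\ref{lem:hard}, we first build an abstract packing problem and then encode it by sizes.

\subsection{Basic definitions}

An \emph{item} has a \emph{kind} and an integer \emph{value}. A \emph{frame} has an integer \emph{target} and two or three \emph{ports}, each labeled with a kind. A \emph{filling} is a bijection from items to ports that preserves kinds, such that the values in each frame sum to its target.

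Some kinds are \emph{wires}. A wire has a nonzero \emph{charge}. Each of its ports is an \emph{input} or an \emph{output}. For each output port we create one \emph{charged} item of that kind, whose value is the charge. For each input port we create one \emph{blank} item, of value $0$. Thus in any filling,
\begin{equation}\label{eq:flow}
\text{on each wire, as many inputs hold charged items as outputs hold blank items.}
\end{equation}

A \emph{gate}, written $(\text{inputs})\to(\text{outputs})$, is a frame whose ports are all wires and whose inputs and outputs have the same total charge. This total is its target. A gate is \emph{idle} if its inputs are blank and its outputs are charged. It is \emph{active} if its inputs are charged and its outputs are blank.

In a filling, every gate is idle or active. To see this, negate the charges of the outputs. The ports that differ from the idle state must then have charges summing to zero. The two or three charges are nonzero and sum to zero, so no proper nonempty subset of them does.

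\subsection{The packing problem}

The construction has integer parameters $d,L\ge1$. Put $R:=2^d$.

\paragraph*{Amplifiers.}
For each $0\le i<d$ we build an amplifier. It has wires $T_i$, $T_{d+i}$, and $S$, with charges $2^i$, $-2^i$, and $-2^i-1$. It also has wires $W_{j,q}$ of charge $q$, for $0\le j\le L$ and $q\in\{\pm1,\pm2\}$. The wires $S$ and $W_{j,q}$ are private to this amplifier. Its gates are:
\begin{itemize}
\item one \emph{source} $()\to(T_i,W_{0,1},S)$, and one gate $(S)\to(T_{d+i},W_{0,-1})$;
\item for $0\le j<L$ and $s\in\{\pm1\}$, $2^j$ copies of each of
\[
(W_{j,s})\to(W_{j+1,2s},W_{j+1,-s}),\qquad (W_{j,2s})\to(W_{j+1,s},W_{j+1,s});
\]
\item for $q\in\{1,2\}$, $2^L$ copies of the \emph{sink} $(W_{L,q},W_{L,-q})\to()$.
\end{itemize}

\paragraph*{Selector.}
For $1\le i<2d$, we add kinds $X_i$ and $Y_i$. For $0\le v<R$, there is an item $X_i(v)$ of value $v$ and an item $Y_i(v)$ of value $-v$. We add $R-1$ \emph{pair frames} with ports $X_i,Y_i$ and target $0$.

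For $0\le i<2d$, we add one frame called \emph{link $i$}, with ports $X_i,T_i,Y_{i+1}$ and target $0$. The ports $X_0$ and $Y_{2d}$ are omitted, and $T_i$ is an input port.

\medskip
Altogether there are at most $d(4L+11)$ kinds and at most $2dR+6d2^L$ frames. All values and targets lie in $[-R,R]$.

The \emph{signature} of a filling is $z=\sum_{i<d}2^iz_i$, where $z_i=1$ if source $i$ is active and $z_i=0$ otherwise.

\begin{lemma}\label{lem:fill}
The fillings have the following properties.
\begin{enumerate}
\item In a filling with signature $z$, link $d$ holds $X_d(z)$ and link $d-1$ holds $Y_d(z)$. For $r\ne z$, the items $X_d(r)$ and $Y_d(r)$ share a frame.
\item If two fillings have different signatures, then there are $2^L$ gates that are all active in one of them and all idle in the other.
\item Every $z\in\{0,\dots,R-1\}$ is the signature of some filling.
\end{enumerate}
\end{lemma}
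\begin{proof}
By \eqref{eq:flow}, the second gate of amplifier $i$ is active exactly when $z_i=1$. So links $i$ and $d+i$ hold wire items of values $2^iz_i$ and $-2^iz_i$.

Let $v_i$ be the value of the $X_i$ item in link $i$, and put $v_0=v_{2d}=0$. The items of kinds $X_i$ and $Y_i$ have total value zero, as does each pair frame. So the $Y_i$ item in link $i-1$ has value $-v_i$. The targets of the links now give
\begin{equation}\label{eq:links}
v_{i+1}=v_i+2^iz_i,\qquad v_{d+i+1}=v_{d+i}-2^iz_i\qquad(0\le i<d).
\end{equation}
Hence $v_d=z$. The remaining items $X_d(r)$ lie in pair frames, each with $Y_d(r)$. This proves the first claim.

In amplifier $i$, exactly $2z_i$ inputs on the wires $W_{0,q}$ hold charged items. By \eqref{eq:flow}, this number doubles from each level $j$ to the next. So exactly $2^Lz_i$ sinks are active, which proves the second claim.

For the third claim, leave amplifier $i$ idle if $z_i=0$. Otherwise activate its first two gates, and then activate gates level by level as \eqref{eq:flow} requires. By symmetry, $W_{j,q}$ and $W_{j,-q}$ need the same number of active inputs. The total on level $j$ is $2^{j+1}$, so this number is at most $2^j$. Thus there are enough gates, and the sinks absorb level $L$. The values defined by \eqref{eq:links} lie in $\{0,\dots,R-1\}$, so the links can be filled. The remaining selector items fill the pair frames.
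\end{proof}

\subsection{Encoding by sizes}

We use the following theorem of Bose and Chowla \cite{BC62}. For every prime $p$, there are $p$ integers in $[1,p^3]$ such that the sum of any three of them, with repetition allowed, determines the summands up to order. The same then holds for sums of two.

Choose a prime $p\in[15\lambda^2,30\lambda^2]$, and set $M:=3p^3+1$ and $K:=\lfloor k/32\rfloor$. Let $R=2^d$ and $2^L$ be the largest powers of two satisfying
\[
M(R+1)\le K/10,\qquad 4\lambda R\le\ell,\qquad 12\lambda2^L\le\ell .
\]
Then $1\le d,L\le\lambda$, and we have $R=\Omega(\min\{k,\ell\}/\lambda^6)$ and $2^L=\Theta(\ell/\lambda)$. There are at most $p$ kinds and at most $\ell$ frames. Give each kind its own Bose--Chowla integer as a \emph{tag}.

We partition $V$ into a family $\caS$ consisting of the following sets.
\begin{itemize}
\item An item of value $v$ and tag $t$ is a set of $4(K+Mv+t)$ vertices.
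\item A frame with $j$ ports, target $s$, and total tag $t$ has an \emph{anchor} of $k-4(jK+Ms+t)$ vertices. As an exception, the anchor of link $d$ has two vertices fewer.
\item There is one \emph{spare} set of two vertices.
\item Further anchors of size $k$ bring the number of anchors to $\ell$.
\end{itemize}
A filling gives a way to group these sets into $\ell$ clusters of size $k$, with the spare joining link $d$. So their total size is indeed $n$. For each $z$, let $P_z$ be a placement obtained from a filling with signature $z$.

\begin{lemma}\label{lem:encode}
In every placement that respects $\caS$, the items sharing a cluster with each anchor form a filling, and the spare is with the anchor of link $d$.
\end{lemma}
\begin{proof}
The terms $Mv+t$ and $Ms+t$ have absolute value at most $M(R+1)\le K/10$. Every anchor therefore has more than $k/2$ vertices, so each cluster contains exactly one anchor. The room next to the anchor of link $d$ is $2$ modulo $4$, while all items have size divisible by $4$. So the spare lies there.

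Suppose the anchor of a frame with $j\in\{2,3\}$ ports shares its cluster with $j'$ items. Their total size divided by $4$ lies in both $[0.9j'K,\,1.1j'K]$ and $[(j-0.1)K,\,(j+0.1)K]$. This forces $j'=j$. The total tags of the items and of the ports are then congruent modulo $M$. Both lie in $[0,M)$, so they are equal, and the kinds match. It follows that the values sum to the target.
\end{proof}

In particular, every placement respecting $\caS$ has a signature.

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Put $\Delta:=K2^L$, so $\Delta=\Omega(n/\lambda)$ and $\Delta\le n/8$. Obtain $\caS_r$ from $\caS$ by transferring one vertex $u_r$ from the set $Y_d(r)$ to the set $X_d(r)$.

\emph{First property.} For $z\ne r$, the placement $P_z$ keeps these two sets together by Lemma~\ref{lem:fill}. So it respects $\caS_r$.

\emph{Second property.} Suppose $P$ respects $\caS_r$. Each cluster has one anchor, and the room next to every anchor is even. The two modified sets are the only non-anchors of odd size, so they share a cluster. Hence $P$ also respects $\caS$. By Lemma~\ref{lem:fill}, its signature is not $r$.

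Next, let $P$ and $P'$ respect $\caS$ and have different signatures. By Lemma~\ref{lem:fill}, we may assume that some $2^L$ gates are active in $P$ and idle in $P'$. The anchor of each such gate shares its cluster with an item in $P$ that is not with it in $P'$. So either the anchor or the item changes cluster. These sets are all disjoint, and each has at least $3K$ vertices. Thus $\dist(P,P')\ge3\Delta$.

Now let $Q$ be any placement. If some placement respecting $\caS$ is at distance less than $\Delta$ from $Q$, let $r$ be its signature. Otherwise let $r=0$. In both cases, every placement respecting $\caS_r$ is at distance at least $\Delta$ from $Q$.

\emph{Third property.} In $P_r$, the cluster $A$ of link $d$ contains $X_d(r)$ and the spare, and the cluster $A'$ of link $d-1$ contains $Y_d(r)$. Since $(\ell-2)(k-1)>n/4$, some third cluster $A''$ contains two vertices $v,v'\notin U$. Move $u_r$ from $A'$ to $A$, the spare from $A$ to $A''$, the vertex $v$ to $A$, and the vertex $v'$ to $A'$. All clusters keep size $k$, and five vertices move. Apart from $v$ and $v'$, every part of $\caS_r$ now lies within one cluster.
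\end{proof}

\section{Conclusion and open questions}\label{sec:con}

The factor $k$ that separates the general problem from the learning variant has the same source in both of our bounds. About $k$ packings can each have a private attack with no cheap repair. Beyond that number, bundles of equal size must appear.

\paragraph*{Fewer clusters.}
Does the ratio $\widetilde O(k^2\ell)$ hold for all $\ell\ge k$? Our restriction on $\ell$ comes mainly from the factor $k^{10}$ in Lemma~\ref{lem:local}.

\paragraph*{Logarithmic factors.}
Our bounds contain powers of $\log n$, so the ratio $2^{O(k)}\ell$ of \cite{BBKRSV21} remains better when $k$ is very small compared with $\ell$. Is $k^{O(1)}\ell$ achievable for all $k$ and $\ell$?

\paragraph*{Running time.}
Our main algorithm keeps a weight for every placement. It would be interesting to obtain a comparable ratio in time polynomial in $n$ for each fixed $k$.

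\end{document}
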